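\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\car}{\mathbf{1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\esp}{{\mathbb E}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]
\title[Spectral statistics at an Anderson critical point]{Spectral
  statistics at an Anderson critical point: power law random band
  matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
  We study real Gaussian band matrices whose entries decay like the
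  inverse of the distance to the diagonal. They are a standard model
  of the critical point of the Anderson transition. For every band
  width, we prove that the eigenvalues repel each other and yet have a
  number variance that grows at least linearly. The local statistics
  are therefore neither Poisson nor Wigner--Dyson. We also prove that
  the eigenvectors are fractal and that the infinite volume operator
  has purely singular continuous spectrum.
  \vskip.5cm\noindent \textsc{R\'esum\'e.} Nous \'etudions les
  matrices de bande gaussiennes r\'eelles dont les coefficients
  d\'ecroissent comme l'inverse de la distance \`a la diagonale. Pour
  toute largeur de bande, nous montrons que la statistique locale des
  valeurs propres n'est ni celle de Poisson ni celle de Wigner--Dyson,
  que les vecteurs propres sont fractals et qu'en volume infini le
  spectre est purement singulier continu.
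\end{abstract}
\setcounter{section}{-1}
\maketitle

\section{Introduction}
On the ring $\Lambda_L=\Z/L\Z$, let $H_L$ be the real symmetric random
matrix
\begin{equation}
  \label{eq:model}
  H_L(x,y)=\frac{\omega_{xy}}{\sqrt{1+(|x-y|/b)^{2\alpha}}}
\end{equation}
where
\begin{itemize}
\item $|x-y|$ is the distance on the ring;
\item the $\omega_{xy}=\omega_{yx}$ are standard Gaussian variables,
  independent up to this symmetry;
\item the band width $b$ and the exponent $\alpha$ are positive and do
  not depend on $L$.
\end{itemize}
This ensemble was introduced by Mirlin, Fyodorov, Dittes, Quezada and
Seligman~\cite{MFDQS} as a one dimensional model of the Anderson
transition. The predicted picture (see~\cite{EM}) is that
\begin{itemize}
\item for $\alpha>1$, the eigenvectors are localized and the
  eigenvalues have Poisson statistics;
\item for $\alpha<1$, the eigenvectors are extended and the local
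  statistics are those of the Gaussian orthogonal ensemble (GOE), that
  is, the $\mathrm{Sine}_1$ process;
\item for $\alpha=1$ and every $b>0$, the model is critical: the
  eigenvectors are neither localized nor extended, and the eigenvalues
  follow statistics of a third kind.
\end{itemize}
Let $E_1\leq\dots\leq E_L$ be the eigenvalues of $H_L$ and
$(\varphi_n)_n$ be associated real normalized eigenvectors. Near an
energy $E$, the eigenvalues are described by the point process
\begin{equation*}
  \Xi(E,L)=\sum_{n=1}^L\delta_{L(E_n-E)}.
\end{equation*}
We prove
\begin{Th}
  \label{thr:0}
  Let $\alpha=1$ and let $b>0$ be arbitrary.
  \begin{enumerate}
  \item Along any given sequence $L\to+\infty$, for almost every $E$,
    the process $\Xi(E,L)$ converges in law neither to a homogeneous
    Poisson process of positive intensity nor to a dilation of\/
    $\mathrm{Sine}_1$.
  \item For any compact interval $J$ and $\delta>0$, there is $c>0$
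    such that, for large $L$, in expectation, all but a fraction
    $\delta$ of the mass of the eigenvectors with energy in $J$ lies
    on sites where $L^{-1+c}\leq\varphi_n(x)^2\leq L^{-c}$.
  \item The operator defined by~\eqref{eq:model} on $\ell^2(\Z)$
    almost surely has purely singular continuous spectrum.
  \end{enumerate}
\end{Th}
\noindent Spectral statistics in the localized phase are well
understood. Minami~\cite{Mi} proved that they are locally Poisson.
Building on~\cite{GK}, Klopp~\cite{Kl} proved that localization,
together with a Wegner and a Minami estimate, gives Poisson statistics
for almost every single sample. One reason for studying these
statistics is the belief that they identify the phase. At the
transition itself, one expects a hybrid behavior: levels repel at short
distance, as in a metal, while their number variance is linear, as in
an insulator~\cite{AZKS,SSSLS,CKL}.

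Point (1) of Theorem~\ref{thr:0} follows from quantitative forms of
these two properties. We state them below for a general variance
profile. To our knowledge, none of the three points of
Theorem~\ref{thr:0} was known for any value of $b$.

\section{The results}
\subsection{The setting and the assumptions}
Let $H_L(x,y)=\sigma(|x-y|)\,\omega_{xy}$ on $\Lambda_L$, with
$(\omega_{xy})$ as above. Our only assumption is
\begin{description}
\item[(PL)] there exists $C_0\geq1$ such that
  $C_0^{-1}\leq(1+r)\sigma(r)\leq C_0$ for all $r\geq0$.
\end{description}
We fix a compact interval $J$ of positive length. The notation
$A\lesssim B$ means $A\leq CB$, where $C$ depends only on $C_0$ and
$J$. The expected number of eigenvalues in $J$ is of order $L$ (see
section~\ref{sec:site}).
\begin{Rem}
  That a hopping $|x-y|^{-d}$ is marginal for localization in
  dimension $d$ goes back to Anderson~\cite{An}. Levitov~\cite{Le}
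  argued that it creates resonances at a constant rate per length
  scale; section~\ref{sec:vectors} is a rigorous version of this idea.
  For localization with power law hopping, see~\cite{AM,JS}. Recent
  results on Poisson statistics include~\cite{FZ,Han}.

  Other intermediate behaviors are known in other settings. Decaying
  or vanishing disorder in dimension one gives singular continuous
  spectrum or non Poissonian statistics~\cite{KLS,KS,KVV}; these models
  do not come from a fixed ergodic operator. The Rosenzweig--Porter
  model, whose coupling is scaled with the volume, has a phase with
  fractal eigenvectors~\cite{SW2}. The closest work we know
  is~\cite{SW1}, on a hierarchical analogue of~\eqref{eq:model}; it
  treats parameters on either side of the critical one.
\end{Rem}

\subsection{The eigenvalues}
In the localized phase, the proportion of level spacings smaller than
$s$ times the mean spacing is of order $s$ (see~\cite{Kl}). Here, it is
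at most that of the GOE, up to a logarithm.
\begin{Th}
  \label{thr:rep}
  Assume (PL). For all $L$ and $0<s\leq1/2$, one has
  \begin{equation*}
    \esp\,\#\{(n,m);\ n\neq m,\ E_n\in J,\ |E_n-E_m|\leq s/L\}
    \lesssim L\,s^2\log(1/s).
  \end{equation*}
\end{Th}
\noindent To count the eigenvalues within about $s$ mean spacings of
$E$, we use
\begin{equation*}
  \mathcal N_s(E,L)=\sum_{n=1}^L\frac1{1+L^2(E_n-E)^2/s^2}.
\end{equation*}
For $\mathrm{Sine}_1$, the variance of this statistic is bounded in
$s$. For a Poisson process, it is proportional to $s$.
\begin{Th}
  \label{thr:var}
  Assume (PL). Let $\mathcal E\subset J$ be a Borel set of positive
  measure. There exist $c>0$ and $s_0\geq1$ such that, for
  $s_0\leq s\leq L$, one has
  \begin{equation*}
    \int_{\mathcal E}\Var\big(\mathcal N_s(E,L)\big)\,dE\geq c\,s.
  \end{equation*}
\end{Th}
\noindent In the language of~\cite{CKL}, the level compressibility is
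positive. From these two estimates, we deduce
\begin{Th}
  \label{thr:neither}
  Assume (PL) and let $L_j\to+\infty$. For almost every $E$, the
  sequence $(\Xi(E,L_j))_j$ converges in law neither to a homogeneous
  Poisson process of positive intensity nor to a dilation of\/
  $\mathrm{Sine}_1$.
\end{Th}

\subsection{The eigenvectors}
A localized eigenvector has its mass on sites where $\varphi(x)^2$ is
of order $1$. For an extended one, this order is $L^{-1}$. We exclude
both by a power of $L$.
\begin{Th}
  \label{thr:vec}
  Assume (PL). For every $\delta>0$, there exists $c>0$ such that, for
  $L$ large,
  \begin{equation*}
    \frac1L\,\esp\sum_{E_n\in J}\ \sum_{x\in\Lambda_L}\varphi_n(x)^2\,
    \car\big\{\varphi_n(x)^2\notin[L^{-1+c},L^{-c}]\big\}\leq\delta.
  \end{equation*}
\end{Th}

\subsection{The operator on the whole line}
Let $H$ be the matrix $(\sigma(|x-y|)\omega_{xy})_{x,y\in\Z}$, acting
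on finitely supported sequences.
\begin{Th}
  \label{thr:sc}
  Assume (PL). Almost surely, $H$ is essentially self-adjoint on
  $\ell^2(\Z)$, its spectrum is $\R$, and this spectrum is purely
  singular continuous.
\end{Th}
\noindent Theorem~\ref{thr:0} is a special case of
Theorems~\ref{thr:neither},~\ref{thr:vec} and~\ref{thr:sc}.
\begin{Rem}
  Our estimates are averaged over the energy. We do not prove that
  $\Xi(E,L)$ converges, nor do we compute the compressibility or the
  predicted multifractal exponents. The logarithm in
  Theorem~\ref{thr:rep} and the dependence of $c$ on $\delta$ in
  Theorem~\ref{thr:vec} are presumably artifacts of the method.
\end{Rem}

\subsection{Outline of the paper}
Section~\ref{sec:tools} collects the tools. The main estimate is proved
in section~\ref{sec:spread}: at energy resolution $\eta$, a wave
spreads over a distance $O(1/\eta)$. Estimating the bonds one length
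scale at a time loses a logarithm, which we cannot afford. We remove
it with an approximate monotonicity in $\eta$ that comes from time
reversal symmetry.

On an arc of length $O(1/\eta)$, the matrix contains an independent GOE
whose entries are of size $\eta$. By the main estimate, this component
acts on most of the wave, so it produces fluctuations of order one at
every scale. In section~\ref{sec:vectors}, we add these fluctuations
over the scales and obtain Theorems~\ref{thr:vec} and~\ref{thr:sc}. In
section~\ref{sec:values}, we add them over space and obtain
Theorem~\ref{thr:var}. That section also contains the proofs of
Theorems~\ref{thr:rep} and~\ref{thr:neither}.

\section{Some tools}
\label{sec:tools}
Except in section~\ref{sec:line}, we work on $\Lambda_L$ and write $H$
for $H_L$. For $z=E+i\eta$ and $0<\eta\leq1$, set
\begin{equation*}
  G=(H-z)^{-1},\qquad U=\im G=\eta\,G^*G,\qquad
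  u_x=U(x,x)=\eta\|G\delta_x\|^2.
\end{equation*}
The matrix $G$ is symmetric and $U$ is real. We denote the transpose by
$^T$, the Hilbert--Schmidt norm by $\|\cdot\|_2$ and the Gaussian
density of $H(0,0)$ by $g$. The symbols $\bP$ and $\bE$ refer to the
pair $(E,H)$, where $E$ is uniform on $J$ and independent of $H$. The
law of $H$ is invariant under the rotations of the ring.

\subsection{Wegner and Minami estimates}
Consider a real symmetric matrix that is the sum of a diagonal matrix,
whose entries are i.i.d. with a bounded density, and of an independent
matrix. Let $n(I)$ be the number of its eigenvalues in $I$. For
$j\leq3$, any set $S$ of $j$ sites and any intervals
$I_1\subset\dots\subset I_j$, one has
\begin{gather}
  \label{eq:det}
  \esp\det\big(U(x,y)\big)_{x,y\in S}\leq C,\\
  \label{eq:nested}
  \esp\big[n(I_1)(n(I_2)-1)\cdots(n(I_j)-j+1)\big]\leq
  CL^j|I_1|\cdots|I_j|,
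\end{gather}
where $C$ depends only on the bound on the density. We refer
to~\cite{Mi,GV,BHS} for~\eqref{eq:det} and to~\cite{CGK}
for~\eqref{eq:nested}.

Let $e_j$ be the elementary symmetric functions of the eigenvalues of
$\car_QU\car_Q$. As these eigenvalues lie in $[0,1/\eta]$, one has
$e_1^2\leq2e_2+e_1/\eta$ and $e_1^3\leq6e_3+3e_1^2/\eta$.
By~\eqref{eq:det}, $\esp\,e_j\lesssim|Q|^j$. Hence,
\begin{equation}
  \label{eq:mom}
  \esp\Big(\sum_{x\in Q}u_x\Big)^3\lesssim(|Q|+\eta^{-1})^3.
\end{equation}

\subsection{The dependence on one diagonal entry}
\label{sec:site}
Let $R$ be the resolvent at $z$ of the restriction of $H$ to
$\Lambda_L\setminus\{0\}$, extended by $0$, and let
$w=(H(0,x))_{x\neq0}$. Set
\begin{equation*}
  \psi=\delta_0-Rw,\qquad a=z+w^TRw,\qquad N=\|\psi\|^2.
\end{equation*}
These functions of $z$ do not depend on $H(0,0)$. The Schur complement
formula and a direct computation give
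\begin{equation}
  \label{eq:schur}
  G=R+\frac{\psi\psi^T}{H(0,0)-a},\qquad a'(z)=\psi^T\psi,\qquad
  \im a=\eta N.
\end{equation}
The eigenvalues of $H$ for which $\varphi_n(0)\neq0$ are the real
solutions of $a(\lambda)=H(0,0)$, and
$\varphi_n(0)^{-2}=N(E_n)=a'(E_n)$. Thus, if $\esp_0$ is the
expectation over $H(0,0)$ only, a change of variables gives, for
$f\geq0$,
\begin{equation}
  \label{eq:rice}
  \esp_0\sum_n\varphi_n(0)^2f\big(E_n,\varphi_n(0)^{-2}\big)=
  \int_\R g(a(\lambda))\,f(\lambda,N(\lambda))\,d\lambda.
\end{equation}
By Boole's identity, the set
$Z_M=\{\lambda\in\R;\ |a(\lambda)-\lambda|>M\}$ has measure
$2\|w\|^2/M$; so $\esp|Z_M|\lesssim1/M$. Taking $M$ large, we see that
the expected number of eigenvalues in $J$ is of order $L$.

Define
\begin{equation*}
  \rho_x=\eta^{-1}\sum_n\varphi_n(x)^2\,
  \car\{\eta/4\leq|E_n-E|\leq\eta\}.
\end{equation*}
By the spectral theorem,
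\begin{equation}
  \label{eq:rho}
  \rho_x\lesssim\min\big(u_x,\ \eta\|U\delta_x\|^2,\
  \eta^3\|\im(G^2)\delta_x\|^2\big).
\end{equation}
\begin{Le}
  \label{le:bias}
  For $\delta>0$, there exists $C_\delta$, independent of $L$ and
  $\eta$, such that
  $\bP(\mathcal A)\leq\delta+C_\delta\,\bE(\rho_0\car_{\mathcal A})$
  for any event $\mathcal A$ that does not depend on $H(0,0)$.
\end{Le}
\begin{proof}
  The set of those $E$ for which $|Z_M\cap[E-\eta,E+\eta]|>\eta$ has
  measure at most $2|Z_M|$. For $M$ large, this event has
  $\bP$-probability at most $\delta$. Outside it,~\eqref{eq:rice} gives
  $\esp_0\rho_0\geq\frac12g(M+1+\max_J|E|)$.
\end{proof}

\subsection{Gaussian inequalities and GOE components}
\label{sec:gauss}
Let $F$ and $F_\beta$ be smooth functions of independent standard
Gaussian variables $(\xi_\beta)_\beta$, with values in a Hilbert space.
Besides the Poincar\'e inequality $\Var F\leq\esp|\nabla F|^2$, we use
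\begin{gather}
  \label{eq:div}
  \esp\Big|\sum_\beta(\xi_\beta F_\beta-\partial_\beta F_\beta)\Big|^2
  \leq\sum_\beta\esp|F_\beta|^2+
  \sum_{\beta,\beta'}\esp|\partial_{\beta'}F_\beta|^2,\\
  \label{eq:interp}
  \big(\esp|\nabla F|^2\big)^2\leq\Var F\cdot
  \esp\big(|\nabla F|^2+|\nabla^2F|^2\big).
\end{gather}
Here, $|\nabla^jF|^2$ is the sum of the squared norms of the partial
derivatives of order $j$. The bound~\eqref{eq:div} follows from two
integrations by parts (see~\cite[section 1.3]{Nu}). To
get~\eqref{eq:interp}, write
$\esp|\nabla F|^2=\esp\langle F-\esp F,
\sum_\beta(\xi_\beta\partial_\beta-\partial_\beta^2)F\rangle$ and
apply~\eqref{eq:div}. By the Cauchy--Schwarz
inequality,~\eqref{eq:interp} remains true if $F$ also depends on other
independent variables on which $\nabla$ does not act.

A GOE on $Q$ is a symmetric matrix $X$ supported on $Q\times Q$ with
independent centered Gaussian entries of variance $1+\delta_{xy}$. For
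a complex matrix $A$ and a complex vector $v$, one computes
\begin{equation}
  \label{eq:goe}
  \|A\car_Q\|_2^2\|\car_Qv\|^2\leq\esp\|AXv\|^2\leq
  2\|A\car_Q\|_2^2\|\car_Qv\|^2.
\end{equation}
Let $(Q_i)_i$ be arcs that are either disjoint, or nested with
$|Q_{i+1}|\geq\frac32|Q_i|$. An arc containing $x$ and $y$ has at least
$1+|x-y|$ sites. So, by (PL), there is $\kappa\in(0,1/2]$, depending
only on $C_0$, such that one can realize
\begin{equation}
  \label{eq:split}
  H=H^\circ+\sum_i\eps_iX_i,\qquad\eps_i=\kappa/|Q_i|.
\end{equation}
Here, all the matrices are independent, $X_i$ is a GOE on $Q_i$, and
$H^\circ$ has independent Gaussian entries, the diagonal ones having
variance at least $\sigma(0)^2/2$. We write $\nabla_i$ for the gradient
in the standard Gaussian coordinates of $X_i$. Thus, $|\nabla_iF|^2$ is
the mean square of the derivative of $F$ in the direction of an
independent copy of $\eps_iX_i$. The same holds for $|\nabla_i^2F|^2$
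with two independent copies.

\section{The spreading of the Green function}
\label{sec:spread}
The central estimate of the paper is
\begin{Th}
  \label{thr:spread}
  Assume (PL). For all $L$, $0<\eta\leq1$ and $\ell>0$, one has
  \begin{equation*}
    \bE\sum_{|x|>\ell}\big(\eta|G(0,x)|^2+\eta^3|G^2(0,x)|^2\big)
    \lesssim\frac1{\ell\eta}.
  \end{equation*}
\end{Th}

\subsection{The proof of Theorem~\ref{thr:spread}}
We call a probability density $p$ admissible if $g/2\leq p\leq2g$, and
we write $\esp_p$ when the diagonal entries of $H$ are i.i.d. with
density $p$. Pick $k\in(2\pi/L)\Z\cap(0,1]$, set $\chi(x)=e^{ikx}$ and
define
\begin{equation*}
  S_p(E,\eta)=\frac{\eta^2}L\,\esp_p\|[G,\chi]\|_2^2=
  \eta^2\,\esp_p\sum_x|\chi(x)-1|^2|G(0,x)|^2.
\end{equation*}
We first prove a bound that loses a logarithmic factor, namely,
\begin{Le}
  \label{le:crude}
  For $p$ admissible, one has
  \begin{equation*}
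    \int_JS_p(E,\eta)\,dE\lesssim k+k^2\eta^{-1}\log^2(2/\eta).
  \end{equation*}
\end{Le}
\noindent To remove this factor, we use
\begin{Le}
  \label{le:mono}
  There exists $k_0>0$ such that, if $k\leq k_0$ and
  $k\leq\eta_-\leq\eta_+:=k\log^2(1/k)$, then, for some admissible $p$
  and all $E$,
  \begin{equation*}
    S_g(E,\eta_-)\lesssim S_p(E,\eta_+)+k.
  \end{equation*}
\end{Le}
\noindent These lemmas give
\begin{equation}
  \label{eq:Sk}
  \int_JS_g(E,\eta)\,dE\lesssim k\quad\text{for }k\leq\eta\leq1.
\end{equation}
Indeed, for $\eta\geq\eta_+$, Lemma~\ref{le:crude} suffices, and, for
$k>k_0$, one uses $S_g\leq4\eta\,\esp u_0\lesssim1$. As
$\|[G^2,\chi]\|_2\leq2\eta^{-1}\|[G,\chi]\|_2$, the
bound~\eqref{eq:Sk} also holds when $G$ is replaced by $\eta G^2$.

Theorem~\ref{thr:spread} is trivial if $\ell\geq L/2$, and it follows
from $\esp u_0\lesssim1$ if $\ell\eta\leq2\pi$. In the remaining case,
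we average~\eqref{eq:Sk} over $k=2\pi j/L$,
$1\leq j\leq m:=\lfloor L/\ell\rfloor$. For $|x|>\ell$, the formula for
the Dirichlet kernel gives $\sum_{j=1}^m\cos(2\pi jx/L)\leq m/4$. So
the average of $|\chi(x)-1|^2$ is at least $1$, and
Theorem~\ref{thr:spread} follows.\qed

\subsection{The proof of Lemma~\ref{le:crude}}
It suffices to treat the real and the imaginary part of $\chi$. Let $f$
be one of them and $T=i[H,f]$. Then,
\begin{equation}
  \label{eq:kubo}
  \eta^2\|[G,f]\|_2^2=\eta^2\|GTG\|_2^2=\tr(UTUT).
\end{equation}
For a bond $\beta=\{x,y\}$, oriented arbitrarily, set
$\sigma_\beta=\sigma(|x-y|)$, $A_\beta=f(y)-f(x)$ and
\begin{equation*}
  P_\beta=\delta_x\delta_y^T+\delta_y\delta_x^T,\qquad
  K_\beta=i(\delta_x\delta_y^T-\delta_y\delta_x^T).
\end{equation*}
Write $T=\sum_rT_r$, where $r=1,2,4,\dots$ and
$T_r=\sum A_\beta\sigma_\beta\omega_\beta K_\beta$, the sum being over
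the bonds of length in $[r,2r)$. For these bonds,
$\sigma_\beta\lesssim1/r$ and $|A_\beta|\lesssim A:=\min(1,kr)$. Let
$\mathcal S_r(E,\eta)=\eta^2\|GT_rG\|_2^2$.

Assume first that $r\eta\geq1$. We apply~\eqref{eq:div} to the
variables $\omega_\beta$ of these bonds and to
$F_\beta=A_\beta\sigma_\beta GK_\beta G$. One has
$\partial_\beta G=-\sigma_\beta GP_\beta G$. Setting
$\bar u_x=r^{-1}\sum_{|y-x|\leq2r}u_y$ and using
$\|G\delta_x\|^2=u_x/\eta$, we get
\begin{gather*}
  \sum_\beta\|F_\beta\|_2^2\lesssim
  \frac{A^2}{r\eta^2}\sum_xu_x\bar u_x,\\
  \sum_{\beta,\beta'}\|\partial_{\beta'}F_\beta\|_2^2\lesssim
  \frac{A^2}{r^2\eta^2}\sum_{x,x'}\bar u_x\bar u_{x'}|G(x,x')|^2\leq
  \frac{A^2}{r^2\eta^3}\sum_xu_x\bar u_x^2.
\end{gather*}
As $G$ is symmetric,
$P_\beta GK_\beta+K_\beta GP_\beta=2G(x,y)K_\beta$. Hence,
\begin{equation*}
  \Big\|\sum_\beta\partial_\beta F_\beta\Big\|_2^2=
  4\Big\|G\Big(\sum_\beta A_\beta\sigma_\beta^2G(x,y)K_\beta\Big)
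  G\Big\|_2^2\lesssim\frac{A^2}{r^4\eta^5}\sum_xu_x.
\end{equation*}
Covering the ring by arcs of length $r$ and using~\eqref{eq:mom}, we
see that $\esp_p\sum_xu_x(1+\bar u_x)^2\lesssim L$. Therefore, for all
$E\in\R$,
\begin{equation}
  \label{eq:golden}
  \esp_p\,\mathcal S_r(E,\eta)\lesssim L\,\frac{\min(1,kr)^2}r
  \quad\text{if }r\eta\geq1.
\end{equation}

Assume now that $\eta<\eta':=1/r$. With
$\pi_\eta(t)=\eta/(t^2+\eta^2)$, one has
\begin{equation*}
  \mathcal S_r(E,\eta)=\sum_{n,m}|\langle\varphi_n,T_r\varphi_m
  \rangle|^2\,\pi_\eta(E_n-E)\,\pi_\eta(E_m-E).
\end{equation*}
Let $I$ be an interval of length $\eta'$. One has
$\pi_\eta\leq(\eta'/\eta)\pi_{\eta'}$. Moreover, for any $\lambda$, the
function $\pi_{\eta'}(\lambda-\cdot)$ varies by a bounded factor on
$I$, and
$\int_I\pi_\eta(\lambda-E)dE\lesssim\int_I\pi_{\eta'}(\lambda-E)dE$.
Thus,
\begin{equation*}
  \int_I\mathcal S_r(E,\eta)\,dE\lesssim
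  \frac{\eta'}\eta\int_I\mathcal S_r(E,\eta')\,dE.
\end{equation*}
Covering $J$ by such intervals and using~\eqref{eq:golden} at $\eta'$,
we obtain $\bE_p\,\mathcal S_r(E,\eta)\lesssim Lk^2/\eta$.

Finally, we sum the square roots of these bounds over $r$. The scales
$r\geq1/\eta$ contribute $O(\sqrt{Lk})$. The others contribute
$O(k\sqrt{L/\eta}\log(2/\eta))$. This proves
Lemma~\ref{le:crude}.\qed

\subsection{The proof of Lemma~\ref{le:mono}}
The argument is suggested by Lloyd's observation~\cite{Ll} that
averaging over a Cauchy potential amounts to increasing $\eta$. Given
$M$, we deform $g$ on $[-2M,2M]$ so as to imitate this effect. The
resulting error is controlled by
\begin{Le}
  \label{le:site}
  Let $q=\eta\|(\chi-1)\psi\|^2$. For $p$ admissible and $M\geq1$, one
  has
  \begin{equation*}
    \esp_p\Big(\frac q{M^2+|a|^2}\Big)\lesssim
    \frac1M\Big(\frac{S_p(E,\eta)}\eta+k\Big).
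  \end{equation*}
\end{Le}
\noindent We postpone its proof to the next subsection.

\smallskip\noindent\emph{The deformation.} Write
$\hat p(a)=\int p(v)(v-a)^{-1}dv$. As $g$ is a Schwartz function,
$|\hat g^{(j)}(a)|\leq C_j(1+|a|)^{-1-j}$ on the closed upper
half-plane. Hence, $i\hat g'=\hat\gamma$, where
$\gamma(v)=\pi^{-1}\re\hat g'(v+i0)$. The function $\gamma$ is smooth
and even, has integral $0$ and satisfies
$|\gamma^{(j)}(v)|\leq C_j(1+|v|)^{-2-j}$.

Let $M=\log^{1/4}(1/k)$. Let $\zeta$ be smooth and even, with
$\car_{[-1,1]}\leq\zeta\leq\car_{[-2,2]}$. Set
\begin{equation*}
  g_1=-(\gamma+\mu)\,\zeta(\cdot/M),\qquad
  p_\eta=g+(\eta-\eta_-)g_1,
\end{equation*}
where the constant $\mu=O(M^{-2})$ is chosen so that $\int g_1=0$. The
function $g_1$ is bounded in $C^2$ and is supported in $[-2M,2M]$,
where $g\geq e^{-CM^2}\gg\eta_+$. So, for $k$ small, $p_\eta$ is
admissible for all $\eta\in[\eta_-,\eta_+]$. We claim that, for
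$\im a>0$,
\begin{equation}
  \label{eq:Omega}
  \Omega(a):=i\hat p_\eta'(a)+\hat g_1(a)\quad\text{satisfies}\quad
  |\Omega(a)|\lesssim(M^2+|a|^2)^{-1}.
\end{equation}
Indeed, $\Omega=\hat\gamma+\hat g_1+i(\eta-\eta_-)\hat g_1'$. The last
term is $O(\eta_+M^3(M^2+|a|^2)^{-1})$, and $\eta_+M^3\leq1$. Next,
$\gamma+g_1=M^{-2}h(\cdot/M)$ with
$|h(v)|+|h'(v)|\lesssim(1+v^2)^{-1}$; thus,
$|\hat\gamma+\hat g_1|\lesssim M^{-2}$. Finally, let $|a|\geq4M$. Then
$|\hat\gamma(a)|\lesssim|a|^{-2}$ and, as $g_1$ is even and has
integral $0$,
$|\hat g_1(a)|\lesssim|a|^{-3}\int v^2|g_1|\lesssim M|a|^{-3}$.

\smallskip\noindent\emph{The contribution of one site.} Let $f$ and $T$
be as in~\eqref{eq:kubo}. We regard $\mathcal S=\tr(UTUT)$ as a
function of site dependent parameters $\eta_x>0$ by setting
$U=\im(H-E-i\,\mathrm{diag}(\eta_x))^{-1}$. The derivative of
$\esp_{p_\eta}\mathcal S$ in $\eta$ is then a sum over the sites. The
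site $0$ contributes the expectation of
\begin{equation*}
  \mathcal D=\int\big(p_\eta(v)\,\partial_{\eta_0}\mathcal S+
  g_1(v)\,\mathcal S\big)\,dv,\qquad v=H(0,0),
\end{equation*}
evaluated at $\eta_x\equiv\eta$. In the first formula
of~\eqref{eq:schur}, only $a=E+i\eta_0+w^TRw$ depends on $\eta_0$. The
matrix $T$ does not depend on $v$. It is purely imaginary and
antisymmetric; in particular, $\psi^TT\psi=0$.
Substituting~\eqref{eq:schur} into $\mathcal S$, we get
\begin{equation*}
  \mathcal S=\tr\big((\im R)T(\im R)T\big)+2\im\frac{b_1}{v-a}
  -\frac{b_2^2}{2|v-a|^2},
\end{equation*}
where $b_1=\psi^TT(\im R)T\psi$ and $b_2=\langle\psi,T\psi\rangle\in\R$.
The sign of the last term is the key point. As
$\int p(v)|v-a|^{-2}dv=\im\hat p(a)/\im a$, we find
\begin{equation}
  \label{eq:D}
  \mathcal D=2\im(b_1\Omega(a))-\frac{b_2^2\,\im\Omega(a)}{2\im a}+
  \frac{b_2^2\,\im\hat p_\eta(a)}{2(\im a)^2},
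\end{equation}
and the last term is non negative.

Let $\tilde f=f-f(0)$ and $q_f=\eta\|\tilde f\psi\|^2$. As $(H-z)\psi$
is supported at $0$, one has $T\psi=i(H-z)\tilde f\psi$. Using
$\psi^TT\psi=0$ once more, we obtain
\begin{equation*}
  \langle T\psi,(\im R)T\psi\rangle=\langle T\psi,UT\psi\rangle=q_f,
  \qquad b_2=2\eta\langle\psi,\tilde f\psi\rangle.
\end{equation*}
Since $\im R$ is real and non negative, the Cauchy--Schwarz inequality
gives $|b_1|\leq q_f$ and $b_2^2\leq4q_f\im a$. By~\eqref{eq:D},
$\mathcal D\geq-4q_f|\Omega(a)|$.

\smallskip\noindent\emph{Conclusion.} We add this bound for
$f=\re\chi$ and $f=\im\chi$ and sum over the sites, using the rotation
invariance. By~\eqref{eq:Omega} and Lemma~\ref{le:site}, the function
$m(\eta)=S_{p_\eta}(E,\eta)+k$ satisfies
\begin{equation*}
  m'(\eta)\geq-4\,\esp_{p_\eta}\big(q|\Omega(a)|\big)\geq
  -\frac CM\,\frac{m(\eta)}\eta.
\end{equation*}
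Thus, $m(\eta_-)\leq(\eta_+/\eta_-)^{C/M}m(\eta_+)$. As
$\eta_+/\eta_-\leq M^8$, this factor is bounded. This proves
Lemma~\ref{le:mono} with $p=p_{\eta_+}$.\qed

\subsection{The proof of Lemma~\ref{le:site}}
Let $\tilde G=R+h\,\psi\psi^T$, where $h=-(i+a)^{-1}$. This is the
resolvent obtained by replacing $H(0,0)$ with $-i$, and $|h|\leq1$. Set
\begin{equation*}
  \mathcal X=\sqrt\eta\,(\chi-1),\quad
  f_x=\mathcal X\tilde G\delta_x,\quad t_x=\tilde G(0,x),\quad
  \phi=(1+M^2|h|^2)^{-1}.
\end{equation*}
Then $\phi\|f_0\|^2=q/(M^2+|i+a|^2)$, so it suffices to bound
$\esp_p(\phi\|f_0\|^2)$.

As a function of $v=H(0,0)$, the vector $(v-a)\mathcal XG\delta_x$ is
affine. Moreover, $|v-a|\leq3|i+a|$ for $|v|\leq1$. Hence,
$\|f_x\|^2\lesssim\int_{-1}^1\|\mathcal XG\delta_x\|^2dv$. By rotation
invariance,
$\esp_p\|\mathcal XG\delta_x\|^2\lesssim S_p/\eta+|\chi(x)-1|^2$. So
(PL) yields
\begin{equation}
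  \label{eq:fx}
  \sum_x\sigma(|x|)^2\,\esp_p\big(\|f_0\|^2+\|f_x\|^2\big)\lesssim
  S_p/\eta+k.
\end{equation}

As $\mathcal X\delta_0=0$, one has
$f_0=-h\sum_{x\neq0}w_x\mathcal XR\delta_x$, and $R$ is independent of
$w$. We insert this into one of the two factors of $\|f_0\|^2$ and
integrate by parts in the Gaussian variables $w_x$. One computes
\begin{equation*}
  h\,\mathcal XR\delta_x=hf_x-t_xf_0,\quad
  \partial_{w_x}h=-2ht_x,\quad
  \partial_{w_x}f_0=-hf_x-t_xf_0
\end{equation*}
and $|\partial_{w_x}\phi|\leq4\phi|t_x|$. As $\phi|h|^2\leq M^{-2}$, we
get
\begin{equation}
  \label{eq:ibp}
  \esp_p(\phi\|f_0\|^2)\lesssim\sum_{x\neq0}\sigma(|x|)^2\,
  \esp_p\big(M^{-2}\|f_x\|^2+\phi|t_x|^2\|f_0\|^2\big).
\end{equation}

To bound the last term, fix all the entries except $v=H(x,x)$. Then,
$\partial_vh=-t_x^2$ and $\partial_vf_0=-t_xf_x$. The function $h$ is
either constant or a M\"obius function of $v$; in the latter case, it
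maps $\R$ injectively into a circle contained in the unit disk. The
part of a circle lying in a disk of radius $r$ has length at most
$2\pi r$. Therefore,
\begin{equation}
  \label{eq:circle}
  \int_\R|t_x|^2dv\leq2\pi,\qquad
  \int_\R\phi|t_x|^2dv\lesssim\frac1M.
\end{equation}
By the first bound,
$\|f_0(v)-f_0(v')\|^2\leq2\pi|\int_{v'}^v\|f_x\|^2|$. If $|v'|\leq1$,
then $p\gtrsim p(v)$ on the segment between $v'$ and $v$. Averaging
over such $v'$, we obtain
\begin{equation*}
  \sup_v\,p(v)\|f_0(v)\|^2\lesssim
  \int_\R\big(\|f_0\|^2+\|f_x\|^2\big)\,p(v)\,dv.
\end{equation*}
The second bound in~\eqref{eq:circle} now gives
\begin{equation*}
  \esp_p(\phi|t_x|^2\|f_0\|^2)\lesssim
  M^{-1}\esp_p(\|f_0\|^2+\|f_x\|^2).
\end{equation*}
Together with~\eqref{eq:fx} and~\eqref{eq:ibp}, this proves
Lemma~\ref{le:site}.\qed

\section{The proofs of Theorems~\ref{thr:vec} and~\ref{thr:sc}}
\label{sec:vectors}
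Let $e=\psi/\|\psi\|$. Both theorems are read off the hyperbolic
derivative of the Herglotz function $a$, that is,
\begin{equation*}
  \Phi(z)=\frac{\eta\,a'(z)}{\im a(z)}=e^Te,\qquad|\Phi|\leq1.
\end{equation*}
As $\eta\to0$, localization would force $\Phi\to1$, and absolutely
continuous spectrum would force $\Phi\to0$. We prove
\begin{Pro}
  \label{pro:Phi}
  For $\delta>0$, there exist $c>0$ and an integer $K\geq1$ such that,
  for $n$ large and $L\geq K2^{n+2}$, with $\bP$-probability at least
  $1-\delta$, one has
  \begin{equation*}
    \int_{2^{-n}}^1|\Phi(E+i\eta)|^2\frac{d\eta}\eta\geq cn
    \quad\text{and}\quad
    \int_{2^{-n}}^1\big(1-\re\Phi(E+i\eta)\big)\frac{d\eta}\eta\geq cn.
  \end{equation*}
\end{Pro}

\subsection{The proof of Proposition~\ref{pro:Phi}}
Note that $1-\re\Phi=2\|\im e\|^2$. Let $Z$ be either $\Phi$ or the
vector $\im e$. We must bound $\int|Z|^2d\eta/\eta$ from below.

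We use~\eqref{eq:split} with $Q_j=\{|x|\leq K2^{j+1}\}$, $0\leq j<n$.
Fix $j$ and $\eta\in[2^{-j-1},2^{-j}]$; then,
$\eps_j/\eta\geq\kappa/(5K)$. Set
$\Theta_i=\eps_i^2\|R\car_{Q_i}\|_2^2$. As $G-R$ has rank one,
$\|G-R\|_2\leq2/\eta$. So~\eqref{eq:mom} gives
\begin{equation}
  \label{eq:Theta}
  (\bE\,\Theta_i^2)^{1/2}\lesssim2^{j-i}\quad\text{for }i\geq j.
\end{equation}
Define the event
\begin{equation*}
  \mathcal G=\big\{\|(1-\car_{Q_j})e\|\leq1/4\big\}\cap
  \big\{\eta\|(\im R)\car_{Q_j}\|_2\geq1\big\}.
\end{equation*}
\begin{Le}
  \label{le:good}
  If $K$ is large, depending on $\delta$ but not on $j$, $\eta$ or $L$,
  then $\bP(\mathcal G)\geq1-\delta$.
\end{Le}
\begin{proof}
  The event $\mathcal G$ does not depend on $H(0,0)$. By
  Lemma~\ref{le:bias}, it suffices to show that
  $\bE(\rho_0\car_{\mathcal G^c})\lesssim1/K$. Let
  $\ell=K2^{j+1}\geq K/\eta$.

  The vector $G\delta_0$ is a multiple of $e$. So, if the first
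  condition fails, then
  $\rho_0\lesssim u_0\leq16\eta\sum_{|x|>\ell}|G(0,x)|^2$, and
  Theorem~\ref{thr:spread} applies.

  If the second condition fails, then $\eta\|U\car_{Q_j}\|_2\leq3$;
  by~\eqref{eq:rho}, $\sum_{|x|\leq\ell}\rho_x\leq C/\eta$. Covering the
  ring by $O(L/\ell)$ arcs of length $\ell$, we see that, always,
  \begin{equation*}
    \sum_y\rho_y\,\car\Big\{\sum_{|x-y|\leq\ell}\rho_x\leq
    C/\eta\Big\}\lesssim\frac L{\ell\eta}\leq\frac LK.
  \end{equation*}
  We conclude by rotation invariance.
\end{proof}
\begin{Le}
  \label{le:grad}
  For all $i$, one has $|\nabla_iZ|^2+|\nabla_i^2Z|\lesssim\Theta_i$.
  On $\mathcal G$, one has
  \begin{equation*}
    |\nabla_jZ|\geq\frac{\eps_j}{2\eta}-C\,\Theta_j^{1/2}|Z|.
  \end{equation*}
\end{Le}
\begin{proof}
  The vector $\psi$ is determined by $\psi(0)=1$ and $(H-z)\psi=0$ away
  from $0$. Hence, its derivatives in the directions of real symmetric
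  matrices $B$ and $B'$ are
  \begin{equation*}
    \partial_B\psi=-RB\psi,\qquad
    \partial_B\partial_{B'}\psi=RBRB'\psi+RB'RB\psi.
  \end{equation*}
  The first and second derivatives of $Z$ with respect to $\psi$ are
  $O(\|\psi\|^{-1})$ and $O(\|\psi\|^{-2})$. So the upper bounds follow
  from~\eqref{eq:goe}. Next, with $\theta_B=\re\langle e,RBe\rangle$,
  one has
  \begin{align*}
    \partial_B\im e&=-(\im R)B\re e-(\re R)B\im e+\theta_B\im e,\\
    \partial_B\Phi&=-2(Re)^TBe+2\theta_B\Phi.
  \end{align*}
  Let $B$ be an independent copy of $\eps_jX_j$, and write $Q=Q_j$. In
  both lines, all the terms but the first have $L^2$ norm
  $O(\Theta_j^{1/2}|Z|)$. By~\eqref{eq:goe}, on $\mathcal G$, the first
  term of the first line has norm at least
  \begin{equation*}
    \eps_j\|(\im R)\car_Q\|_2\big(3/4-\|\im e\|\big)\geq
    \frac{3\eps_j}{4\eta}-\Theta_j^{1/2}\|\im e\|.
  \end{equation*}
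  The first term of the second line has norm at least
  $2\eps_j|\langle\car_Qe,Re\rangle|$. As $\im e=\eta R^*e$, one has
  \begin{equation*}
    \im\langle e,Re\rangle=\eta\|R^*e\|^2=\frac{1-\re\Phi}{2\eta}.
  \end{equation*}
  On $\mathcal G$, this norm is therefore at least
  $(\eps_j/\eta)(1/2-|\Phi|)$. Since $\eps_j/\eta\leq\Theta_j^{1/2}$ on
  $\mathcal G$, the lemma is proved.
\end{proof}
\noindent Let $\bE_i$ be the conditional expectation given $E$,
$H^\circ$ and $X_0,\dots,X_i$; for $i=-1$, we condition on $E$ and
$H^\circ$ only. By Lemma~\ref{le:grad},~\eqref{eq:interp} and
$|Z|\leq1$,
\begin{equation*}
  \begin{split}
    \frac\kappa{10K}\,\bE_{j-1}\car_{\mathcal G}&\leq
    \bE_{j-1}|\nabla_jZ|+C\,\bE_{j-1}\big(\Theta_j^{1/2}|Z|\big)\\
    &\lesssim\big(\bE_{j-1}|Z|^2\big)^{1/4}
    \big(1+\bE_{j-1}\Theta_j^2\big)^{1/4}.
  \end{split}
\end{equation*}
By Lemma~\ref{le:good},~\eqref{eq:Theta} and Markov's inequality, with
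probability at least $1-3\delta$, one has
$\bE_{j-1}\car_{\mathcal G}\geq1/2$ and
$\bE_{j-1}\Theta_j^2\lesssim1/\delta$. In this case,
$\bE_{j-1}|Z|^2\geq c_\delta$ for some $c_\delta>0$. Define
\begin{equation*}
  Y_j=\int_{2^{-j-1}}^{2^{-j}}|Z(E+i\eta)|^2\frac{d\eta}\eta.
\end{equation*}
Applying Markov's inequality to the logarithmic measure of the set of
exceptional $\eta$, we get
\begin{equation}
  \label{eq:drift}
  \bP\Big(\sum_{j<n}\bE_{j-1}Y_j\geq\frac{c_\delta\log2}2\,n\Big)\geq
  1-6\delta.
\end{equation}

It remains to remove the conditional expectations. For $j\leq i<n$, let
$d_{j,i}=\bE_iY_j-\bE_{i-1}Y_j$. By the Poincar\'e inequality,
Lemma~\ref{le:grad} and~\eqref{eq:Theta},
$\bE\,d_{j,i}^2\leq\bE|\nabla_iY_j|^2\lesssim2^{j-i}$. For fixed $m$,
the variables $(d_{j,j+m})_j$ are orthogonal. Hence,
\begin{equation*}
  \Big\|\sum_{j<n}(Y_j-\bE_{j-1}Y_j)\Big\|_{L^2(\bP)}\leq
  \sum_{m\geq0}\Big\|\sum_jd_{j,j+m}\Big\|_{L^2(\bP)}\lesssim\sqrt n.
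\end{equation*}
As $\delta$ is arbitrary, this and~\eqref{eq:drift} prove
Proposition~\ref{pro:Phi}.\qed

\subsection{The proof of Theorem~\ref{thr:vec}}
By~\eqref{eq:rice} and rotation invariance, it suffices to find, for
each $\delta>0$, some $c>0$ such that
\begin{equation}
  \label{eq:goal}
  \bP\big(L^c\leq N(E)\leq L^{1-c}\big)\geq1-2\delta
  \quad\text{for }L\text{ large}.
\end{equation}
We apply Proposition~\ref{pro:Phi} with the largest admissible $n$ and
set $\eta=2^{-n}$; thus, $4K\leq L\eta\leq8K$.

By~\eqref{eq:schur}, $t\,\partial_t\log N(E+it)=\re\Phi(E+it)-1$. As
$N\geq1$, we obtain
\begin{equation}
  \label{eq:logN}
  \log N(E)\geq\int_0^1\big(1-\re\Phi(E+it)\big)\frac{dt}t.
\end{equation}
This gives the lower bound in~\eqref{eq:goal}.

For the upper bound, we use an almost orthogonality argument that is
familiar from the theory of Bloch functions (see~\cite{Ma}). Let
$v(E,t)=\log\im a(E+it)$. As $\im a$ is positive and harmonic,
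$\Delta v=-|\Phi|^2/t^2$ and, for $1\leq j\leq3$, the derivatives of
$v$ of order $j$ are $O(t^{-j})$. Setting $A_t=t^2\partial_E^2v$, one
has $t\,\partial_t(v-t\partial_tv)=|\Phi|^2+A_t$. Therefore,
\begin{equation}
  \label{eq:bloch}
  v(E,\eta)=v(E,1)-\int_\eta^1|\Phi|^2\frac{dt}t-
  \int_\eta^1A_t\frac{dt}t+O(1).
\end{equation}
Let $\zeta\geq\car_J$ be smooth and compactly supported. For
$t\leq t'\leq1$, an integration by parts gives
$|\int\zeta A_tA_{t'}dE|\lesssim t/t'$. So the last integral
in~\eqref{eq:bloch} is $O(\sqrt n)$ in $L^2(J)$. Moreover,
$v(E,1)\leq\|w\|^2$.

If $(\lambda_m)_m$ are the eigenvalues of the restriction of $H$ to
$\Lambda_L\setminus\{0\}$, then
\begin{equation*}
  \log\frac{N(E)}{N(E+i\eta)}\leq
  \sum_m\log\Big(1+\frac{\eta^2}{(\lambda_m-E)^2}\Big).
\end{equation*}
The integral of the right hand side over $\R$ is at most
$2\pi L\eta\leq16\pi K$. As $\log N(E+i\eta)\leq v(E,\eta)+\log L$, we
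conclude that
\begin{equation*}
  \log N(E)\leq\log L-\int_\eta^1|\Phi|^2\frac{dt}t+\mathcal R,\qquad
  \bE|\mathcal R|\lesssim K+\sqrt n.
\end{equation*}
With Proposition~\ref{pro:Phi}, this proves~\eqref{eq:goal} and
Theorem~\ref{thr:vec}.\qed

\subsection{The proof of Theorem~\ref{thr:sc}}
\label{sec:line}
Almost surely, the columns of $H$ are in $\ell^2(\Z)$, so $H$ is
symmetric. Essential self-adjointness follows from a classical argument
of Murray and von Neumann. The polar decomposition of
$\overline H\pm i$ yields a translation covariant isometry $W$ onto the
range of $\overline H\pm i$. By stationarity,
$\esp\|W^*\delta_x\|^2=\esp\|W\delta_x\|^2=1$. So, almost surely, this
closed range contains every $\delta_x$.

Identify $\Lambda_L$ with an interval centered at $0$, and build $H_L$
and $H$ from the same variables. Then
$\esp\|(H_L-H)\delta_x\|^2\to0$ for each $x$. Along a subsequence,
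$H_L\to H$ almost surely in the strong resolvent sense. Let $\mu_0$ be
the spectral measure of $H$ at $\delta_0$. By section~\ref{sec:site},
$\esp\,\mu_0(J)>0$ for every $J$. As the spectrum is non random by
ergodicity, it equals $\R$.

Define $a$ by $G(0,0)=(H(0,0)-a)^{-1}$; this function does not depend
on $H(0,0)$. Set $N=\im a/\eta$ and $\Phi=\eta a'/\im a$. These are
limits of their finite volume versions. So Proposition~\ref{pro:Phi}
and~\eqref{eq:logN} hold for $H$, with $N(E):=N(E+i0)$. As $\delta$ is
arbitrary, $\bP$-almost surely, one has
\begin{equation*}
  N(E)=+\infty\quad\text{and}\quad
  \Phi(E+i\eta)\not\to0\text{ as }\eta\to0.
\end{equation*}

For almost every $E$, the function $a$ has a finite non tangential
limit different from $H(0,0)$. At such an $E$, Cauchy's estimate gives
$\eta a'(E+i\eta)\to0$. Since $\Phi\not\to0$, the limit of $a$ is real.
Thus, $\im G(0,0)$ tends to $0$ almost everywhere in $J$, and $\mu_0$
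is singular in $J$.

Next, $\eta\im G(0,0)\leq1/N(E+i\eta)$. So the atoms of $\mu_0$ in $J$
lie in $\{E\in J;\ N(E)<\infty\}$. This set has Lebesgue measure $0$
and does not depend on $H(0,0)$. By spectral averaging~\cite{SiWo},
the measure $\esp_0\,\mu_0$ is absolutely continuous. Hence, almost
surely, $\mu_0$ has no atom in $J$.

The same holds for every $\delta_x$ and every $J$. This proves
Theorem~\ref{thr:sc}.\qed

\section{The proofs of Theorems~\ref{thr:rep},~\ref{thr:var}
  and~\ref{thr:neither}}
\label{sec:values}
\subsection{The proof of Theorem~\ref{thr:var}}
Let $\eta=s/L$ and $F=\mathcal N_s(E,L)=\eta\im\tr G$. Pick $K\geq1$
large, set $\ell=\lceil K/\eta\rceil$ and assume $s\geq K$, so that
$\ell\leq L$. Partition the ring into arcs $(Q_i)_i$ with
$\ell\leq|Q_i|\leq2\ell$ and use~\eqref{eq:split}. Let $\nabla$ be the
gradient in all the $X_i$, and write $\car_i$ for $\car_{Q_i}$. One has
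\begin{equation*}
  \partial_BF=-\eta\im\tr(G^2B),\qquad
  \partial_B\partial_{B'}F=\eta\im\tr(G^2BGB'+GBG^2B').
\end{equation*}
Hence,
\begin{gather*}
  |\nabla F|^2=2\eta^2\sum_i\eps_i^2\|\car_i\im(G^2)\car_i\|_2^2,\\
  |\nabla^2F|^2\lesssim\frac{\eta^2}{\ell^4}\sum_{i,j}
  \|\car_jG^2\car_i\|_2^2\|\car_jG\car_i\|_2^2\leq
  \frac1{\ell^4\eta^2}\sum_i\Big(\sum_{x\in Q_i}u_x\Big)^2.
\end{gather*}
As $\esp\|G^2\|_2^2\lesssim L\eta^{-3}$ and $\ell\eta\geq1$, the
bound~\eqref{eq:mom} gives, for every $E$,
\begin{equation}
  \label{eq:upper}
  \esp\big(|\nabla F|^2+|\nabla^2F|^2\big)\lesssim L\eta=s.
\end{equation}

We now bound the gradient from below. Lemma~\ref{le:bias}, applied to
the event $\{E\in\mathcal E\}$, and~\eqref{eq:rho} yield
\begin{equation*}
  \int_{\mathcal E}\esp\|\im(G^2)\|_2^2\,dE\geq c_1L\eta^{-3},
\end{equation*}
where $c_1>0$ depends on $\mathcal E$ but not on $K$. Under a uniform
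random rotation of the partition, two sites $x$ and $y$ fall into
different arcs with probability at most $|x-y|/\ell$. This is at most
$K^{-1/2}$ if $|x-y|\leq\sqrt K/\eta$. For the other pairs, we use
Theorem~\ref{thr:spread}. By rotation invariance, we get
\begin{equation*}
  \int_J\esp\sum_{i\neq j}\|\car_iG^2\car_j\|_2^2\,dE\lesssim
  K^{-1/2}L\eta^{-3}.
\end{equation*}
Fix $K$ so that the left hand side is at most $c_1L\eta^{-3}/2$. As
$\eps_i\gtrsim\eta/K$, we obtain
$\int_{\mathcal E}\esp|\nabla F|^2dE\gtrsim c_1K^{-2}s$. On the other
hand,~\eqref{eq:interp} and~\eqref{eq:upper} give
$(\esp|\nabla F|^2)^2\lesssim s\Var F$. Integrating over $\mathcal E$
and using the Cauchy--Schwarz inequality, we obtain
Theorem~\ref{thr:var} with $s_0=K$.\qed

\subsection{The proof of Theorem~\ref{thr:rep}}
We use~\eqref{eq:split} with the single arc $\Lambda_L$. Thus,
$LH=LH^\circ+B(\kappa^2)$, where $B$ is a symmetric matrix valued
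Brownian motion and $B(1)$ is a GOE. The eigenvalues $(x_n(t))_n$ of
$LH^\circ+B(t)$ perform Dyson's Brownian motion~\cite{Dy}, whose
generator is
\begin{equation*}
  \sum_n\partial_n^2+\sum_{n\neq m}\frac1{x_n-x_m}\,\partial_n.
\end{equation*}
At each time,~\eqref{eq:nested} applies thanks to the diagonal of
$H^\circ$. Let $\zeta=1/\cosh$. For $0<r\leq r'$, covering $\R$ by
intervals of length $\min(r,1)$, we obtain
\begin{equation}
  \label{eq:count}
  \begin{aligned}
    &\esp\sum\zeta(x_n/L)\,\car\{|x_n-x_m|\leq r\}\lesssim Lr,\\
    &\esp\sum\zeta(x_n/L)\,\car\{|x_n-x_m|\leq r,\ |x_n-x_l|\leq r'\}
    \lesssim Lrr',
  \end{aligned}
\end{equation}
where the sums run over distinct indices.

The gap between two isolated eigenvalues evolves like the modulus of a
planar Brownian motion. So we test against the planar heat kernel. Set
$\tau=\theta^2=s^2+\kappa^2-t\leq1$ and
\begin{equation*}
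  h(x)=\frac1\tau e^{-x^2/(8\tau)},\quad
  f(x,y)=h(x-y)\,\zeta\Big(\frac{x+y}{2L}\Big),\quad
  m(t)=\esp\sum_{n\neq n'}f(x_n,x_{n'}).
\end{equation*}
By~\eqref{eq:count}, $m(0)\lesssim L$. The expectation in
Theorem~\ref{thr:rep} is $O(s^2m(\kappa^2))$. Hence, it suffices to
show that
\begin{equation}
  \label{eq:mprime}
  |m'(t)|\lesssim L/\tau.
\end{equation}

As $\partial_\tau h=2(h''+h'/x)$, the terms of $m'$ that involve only
two eigenvalues reduce to $h\,\zeta''/(2L^2)$. By~\eqref{eq:count},
they contribute $O(1/(L\theta))$. The other terms form a sum over the
unordered triples of eigenvalues. A triple contributes
\begin{equation*}
  \Upsilon=2\sum\frac{\partial_1f(x,y)}{x-y'},
\end{equation*}
where $(x,y,y')$ runs over its six orderings. For $j\leq2$, one has
\begin{equation}
  \label{eq:df}
  |\partial_1^jf(x,y)|\lesssim
  \theta^{-2-j}e^{-10|x-y|/\theta}\zeta(x/L).
\end{equation}
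Label the triple $\{x,y,y'\}$ so that $\{x,y\}$ is its closest pair,
and let $D$ be its diameter. We claim that
\begin{equation}
  \label{eq:triple}
  |\Upsilon|\lesssim\zeta(x/L)\,\theta^{-2}e^{-|x-y|/\theta}
  \big((\theta+D)^{-2}+L^{-2}\big).
\end{equation}
If $D\leq\theta$, group the six terms according to the second argument
of $f$. This gives three divided differences of $\partial_1f$,
and~\eqref{eq:df} applies. If $D>\theta$, note that $y'$ is at distance
at least $D/2$ from the segment between $x$ and $y$. The two terms in
which $y'$ is not an argument of $f$ add up to
\begin{equation*}
  h'(x-y)\,\zeta\cdot\Big(\frac1{x-y'}-\frac1{y-y'}\Big)+
  \frac{h(x-y)\,\zeta'}{2L}\Big(\frac1{x-y'}+\frac1{y-y'}\Big),
\end{equation*}
where $\zeta$ and $\zeta'$ are evaluated at $(x+y)/(2L)$. This
satisfies~\eqref{eq:triple}, as $(LD)^{-1}\leq D^{-2}+L^{-2}$. The two
terms in which $y'$ is the second argument of $f$ form a divided
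difference. The last two terms have denominators of size at least
$D/2$. By~\eqref{eq:df}, these four terms contribute
$O(\zeta(x/L)\theta^{-4}e^{-4D/\theta})$. This
proves~\eqref{eq:triple}.

We now sum~\eqref{eq:triple} using~\eqref{eq:count}. The term $L^{-2}$
contributes $O(1/\theta)$, as there are at most $L$ choices for $y'$.
Letting $r\leq r'$ run over $\{\theta,2\theta,4\theta,\dots\}$, the
other term contributes at most a constant times
\begin{equation*}
  \sum_{r\leq r'}\theta^{-2}e^{-r/(2\theta)}(r')^{-2}\,Lrr'\lesssim
  L\theta^{-2}.
\end{equation*}
This proves~\eqref{eq:mprime} and Theorem~\ref{thr:rep}.\qed

\subsection{The proof of Theorem~\ref{thr:neither}}
Let $P_s(E,L)$ be the expected number of ordered pairs $(x,y)$ of
distinct points of $\Xi(E,L)$ such that $0<x<1$ and $|x-y|<s$.
Theorem~\ref{thr:rep}, applied to a neighborhood of $J$, gives
$\int_JP_s(E,L)dE\lesssim s^2\log(1/s)$. By Fatou's lemma, for almost
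every $E$,
\begin{equation*}
  \liminf_{s\to0}\ \liminf_{j\to+\infty}\ s^{-1}P_s(E,L_j)=0.
\end{equation*}
If $\Xi(E,L_j)$ converged to a Poisson process of intensity $\nu>0$,
this quantity would be at least $2\nu^2$.

The structure factor of $\mathrm{Sine}_1$ is bounded by $C|k|$
(see~\cite{Me}). So the variance of a linear statistic is bounded by a
constant times the squared homogeneous $H^{1/2}$ norm of the test
function. This norm is invariant under dilations. Hence, there is an
absolute constant $C_1$ that bounds the variance of
$\sum(1+x^2/s^2)^{-1}$ for all $s$ and all dilations of
$\mathrm{Sine}_1$.

By~\eqref{eq:mom}, $\esp\,\mathcal N_s(E,L)^3\lesssim s^3$ for
$1\leq s\leq L$. By~\eqref{eq:nested}, the points of $\Xi(E,L)$ outside
$[-r,r]$ contribute $O(s^2/r)$ to $\esp\,\mathcal N_s(E,L)$. So
convergence in law of $\Xi(E,L_j)$ implies convergence of these
variances. Thus, any $E\in J$ at which the limit is a dilation of
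$\mathrm{Sine}_1$ belongs to
\begin{equation*}
  \mathcal E=\Big\{E\in J;\ \limsup_{j\to+\infty}
  \Var\mathcal N_s(E,L_j)\leq C_1\text{ for all integers }s\geq1\Big\}.
\end{equation*}
If $\mathcal E$ had positive measure, Theorem~\ref{thr:var} and the
reverse Fatou lemma would give $cs\leq C_1|\mathcal E|$ for all large
integers $s$, which is impossible. As $J$ is arbitrary,
Theorem~\ref{thr:neither} is proved.\qed

\end{document}
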